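\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{question}{Question}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{theorema*}{Theorem A}
\newtheorem*{theoremb*}{Theorem B}
\newtheorem*{theoremc*}{Theorem C}
\newtheorem*{theoremd*}{Theorem D}

\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\dW}{d_{\mathcal W}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\area}{area}

\title{Codisc bundles of Finsler surfaces and the marked length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Finsler surface, marked length spectrum, symplectic embedding, Anosov flow}
\subjclass[2020]{53D35, 53C60, 53C22, 37D40}

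\begin{document}

\begin{abstract}
We show that the unit codisc bundle of an Anosov Finsler metric on a closed orientable surface can be moved by a Hamiltonian diffeomorphism into the open unit codisc bundle of an arbitrary Finsler metric if and only if its marked length spectrum is uniformly smaller. Neither metric has to be reversible.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%

This paper is about an embedding problem in dimension four: {\sl given two Finsler metrics on a closed surface, to decide whether the unit codisc bundle of the first can be moved into that of the second by a Hamiltonian diffeomorphism.} The lengths of shortest closed geodesics give one obstruction for each free homotopy class. We prove that there are no others when the geodesic flow of the first metric is Anosov, and so in particular when it is a Riemannian metric of negative curvature.

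Throughout, $M$ is a closed orientable surface of genus at least two, and Hamiltonian diffeomorphisms of $T^*M$ are generated by smooth, compactly supported functions. Our metrics may be non-reversible.

\begin{definition*}
A {\sl Finsler metric} is a positively one-homogeneous function $F$ on $TM$ such that, off the zero section, $F$ is smooth and positive and the fiberwise Hessian of $F^2$ is positive definite. The dual norm is denoted by $F^*$, and the {\sl unit codisc bundle} is $\{F^* \leq 1\} \subset T^*M$. The {\sl marked length spectrum} assigns to every nontrivial free homotopy class $\gamma$ of oriented loops the least length of a loop in $\gamma$.
\end{definition*}

We fix two Finsler metrics $F_0$ and $F_1$, and assume only that {\sl the geodesic flow of $F_0$ is Anosov.} We write $D_0, D_1$ for their codisc bundles, $\ell_0, \ell_1$ for their marked length spectra, and
$$
r := \sup_\gamma \frac{\ell_0(\gamma)}{\ell_1(\gamma)} .
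$$

The obvious source of embeddings is a length-decreasing diffeomorphism of $M$. For two hyperbolic metrics, Thurston~\cite{Th} proved that $r$ is the best Lipschitz constant of a homeomorphism homotopic to the identity. In variable negative curvature, however, Gogolev and Marshall Reber~\cite{GMR} showed that all closed geodesics can be lengthened without there being a diffeomorphism that contracts every tangent vector. On the symplectic side, obstructions from closed geodesics go back to Biran, Polterovich, and Salamon~\cite{BPS} and Weber~\cite{We}. Stojisavljevi\'c and Zhang~\cite{SZ} used closed geodesics to bound from below the symplectic Banach--Mazur distance between codisc bundles. The closest result in the direction that concerns us is numerical: the inequality $\ell_0 \leq \ell_1$ implies an inequality of areas. This was proved by Croke and Dairbekov~\cite{CD} for two negatively curved Riemannian metrics, and recently by Cossarini and Sabourau~\cite{CS} for reversible Finsler metrics with $F_0$ Anosov. We produce the embedding that lies behind this inequality.

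The argument has two parts, one symplectic and one analytic.

\medskip
\noindent{\sl Part I. Isotopies associated to a family of Lagrangian graphs.}
The weak unstable foliation $\W$ of $N := \partial D_0$ is transverse to the fibers of $N \rightarrow M$. The differential of a function $v : N \rightarrow \R$ along the leaf through $z$ may therefore be seen as a covector $\dW v(z)$ with the same base point as $z$. The map
$$
\Phi_v : N \longrightarrow T^*M, \qquad \Phi_v(z) = z + \dW v(z),
$$
sends the leaves to Lagrangian graphs. Let $E$ be the Banach space of $C^1$ functions $v$ on $N$ for which $\dW v$ has a continuous derivative along the fibers. Call $v \in E$ {\sl admissible} if $\Phi_v$ restricts to an embedding on every fiber. This is an open condition in $E$.

\begin{theorema*}
Let $v_t$, $0 \leq t \leq 1$, be a continuous path of admissible functions, and let $0 < \kappa < 1$ and $\lambda > 0$. If $F_0^*(-\dW v_0) < 1 - \kappa$ and $F_1^* \circ \Phi_{v_1} < \lambda$, then some Hamiltonian diffeomorphism maps $\kappa D_0$ into the interior of $\lambda D_1$.
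\end{theorema*}

\noindent{\sl Part II. Viscous Busemann functions.}
It is not hard to push each leaf into $\lambda D_1$ when $\lambda > r$. The difficulty is to keep the leaves from running into each other. We make them all graphs of differentials of solutions of one elliptic equation. Two leaves then meet exactly where a difference of two solutions has a critical point, and in the plane this can be excluded by the maximum principle.

\begin{theoremb*}
For every $\lambda > r$ and $0 < \kappa < 1$ there is a continuous path of admissible functions with $F_0^*(-\dW v_0) < 1 - \kappa$ and $F_1^* \circ \Phi_{v_1} < \lambda$.
\end{theoremb*}

The equation is a foliated version of the cell problem of Lions, Papanicolaou, and Varadhan~\cite{LPV}, with a viscosity term as in Gomes~\cite{Go}. Linear diffusions along the weak foliations of geodesic flows were studied by Hamenst\"adt~\cite{Ha}, among others. The argument on critical points is that of the Rad\'o--Kneser--Choquet theorem, in the spirit of Alessandrini and Nesi~\cite{AN}.

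Together with the known obstruction, Theorems~A and~B solve the problem.

\begin{theoremc*}
The infimum of the numbers $\lambda$ for which some Hamiltonian diffeomorphism maps $D_0$ into $\lambda D_1$ is equal to $r$. In particular, $D_0$ can be moved into the interior of $D_1$ if and only if $r < 1$.
\end{theoremc*}

The Holmes--Thompson area of a metric is the symplectic volume of its codisc bundle divided by $\pi$. We thus recover the area inequality of~\cite{CD, CS}, now without reversibility.

\begin{theoremd*}
The Holmes--Thompson areas satisfy $\area(F_0) \leq r^2 \area(F_1)$.
\end{theoremd*}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Busemann functions of an Anosov metric}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We join the two metrics by the Finsler metrics $F_t$ whose Hamiltonians are
$$
H_t := \tfrac12 (F_t^*)^2 = \tfrac{1-t}{2}(F_0^*)^2 + \tfrac{t}{2}(F_1^*)^2, \qquad 0 \leq t \leq 1 .
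$$
We write $\ell_t$ for the marked length spectrum of $F_t$ and $d_t$ for its oriented distance on the universal cover $\Mt$. The numbers $r_t := \sup \ell_0/\ell_t$ stay between two positive constants. Norms, balls, and the Laplacian $\Delta$ refer to a fixed hyperbolic metric on $M$. Unless we say otherwise, $C$ denotes constants that depend only on this metric, $F_0$, and $F_1$.

We shall use the following facts about the geodesic flow on $N$.

\begin{enumerate}
\item[(i)] The foliation $\W$ is transverse to the fibers (G.~and M.~Paternain~\cite{PP}).
\item[(ii)] The plane field $T\W$ is $C^1$, and its first derivatives are {\sl log-Lipschitz}, that is, they have modulus of continuity $O(s|\log s|)$. This holds for every smooth volume-preserving Anosov flow in dimension three (Hurder and Katok~\cite{HK}).
\item[(iii)] The leaves are smooth, vary continuously in the $C^\infty$ topology, and are dense. The flow is topologically mixing and has the specification property (see~\cite{FH}).
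\end{enumerate}
By density and compactness, for any arc transverse to $\W$ there is a radius such that every leafwise disc of that radius meets the arc. One radius serves for all arcs of a given length in the fibers.

Pull $N$ back to $\Mt$, and let $S$ be the fiber over a base point $o$. By~(i), the leaf through $\xi \in S$ is a graph over $\Mt$. It is tangent to the flow, hence Lagrangian, and so it is the graph of $db_\xi$ for a unique {\sl Busemann function} $b_\xi$ with $b_\xi(o) = 0$. All derivatives of $b_\xi$ of positive order are bounded, and $(x,\xi) \mapsto db_\xi(x)$ is a $C^1$ diffeomorphism from $\Mt \times S$ onto the pulled-back bundle. To a function $v$ on $N$ we associate the functions
$$
v_\xi(x) := v(db_\xi(x)), \qquad u_\xi := b_\xi + v_\xi
$$
on $\Mt$, so that $\Phi_v(db_\xi(x)) = du_\xi(x)$.

Let $X_\xi$ be the $F_0$-unit vector field with $db_\xi(X_\xi) = 1$. Its orbits are the geodesics in the leaf $\xi$, and any two of them stay at bounded distance in backward time. Being calibrated by Busemann functions, all $F_0$-geodesics in $\Mt$ minimize length. In particular, a closed $F_0$-geodesic in the class $\gamma$ has length $\ell_0(\gamma)$.

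Choose a smooth metric on the fibers of $N$ and let $P(x,\xi)$ be the length of $\partial_\xi db_\xi(x)$. This is the linear holonomy of $\W$, so $\tau := d_x \log P$ is a continuous map from $N$ to $T^*M$. Since $TN/T\W$ is the stable bundle, the averages of $\tau(X_\xi)$ over orbit segments of some fixed length $T$ are negative. Let $f$ be a close smooth approximation of $\tau(X_\xi)$, let $\varphi_s$ be the flow, and multiply lengths in the fibers by the exponential of $T^{-1}\int_0^T (T-s) f \circ \varphi_s \, ds$. After this change, {\sl $\tau(X_\xi)$ is negative everywhere.}

For an arc $I \subset S$, let $\rho_I(x) := \int_I P(x,\xi)\, d\xi$ be its length in the fiber over $x$. Then $d\log\rho_I$ is an average of values of $\tau$, and
\begin{equation}\label{rho}
|d \log \rho_I| \leq C, \qquad |db_\xi - db_\eta| \leq C\rho_I \quad \text{for } \xi, \eta \in I .
\end{equation}

\begin{lemma}\label{contraction}
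There are constants $\sigma, \rho_0 > 0$ and $0 < \theta < 1/4$ such that
$$
F_0^*(db_\xi + \sigma \, d\log\rho_I) \leq 1 - 3\theta
$$
wherever $\rho_I < \rho_0$, for all $\xi \in I$. With $P(\cdot,\xi)$ in place of $\rho_I$, the inequality holds everywhere.
\end{lemma}

\begin{proof}
We have $F_0^*(db_\xi + \sigma\tau) = 1 + \sigma\tau(X_\xi) + O(\sigma^2)$, and $\tau$ is uniformly continuous.
\end{proof}

The marked length spectrum enters only through the next two lemmas.

\begin{lemma}\label{regularization}
For every $\theta' > 0$ there are constants $R$ and $C'$ with the following property. Let $0 < k \leq 1$, and let $f \in C^1(\Mt)$ satisfy $F_0^*(df) \leq k$ on the $R$-neighborhood of a set $\Omega$. Then for each $t$ there is a smooth function $\tilde f$ near $\overline\Omega$ with
$$
|\tilde f - f| \leq C', \qquad |\Delta \tilde f| \leq C', \qquad F_t^*(d\tilde f) \leq (k + \theta') r_t .
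$$
\end{lemma}

\begin{proof}
Given $x, y \in \Mt$, apply specification to the $F_0$-geodesic from $x$ to $y$. This gives a point $x'$ on a lift of a closed geodesic, with deck transformation $\gamma$, such that $x'$ and $\gamma x'$ are within distance $C$ of $x$ and $y$. Since $d_0(x',\gamma x') = \ell_0(\gamma) \leq r_t\, d_t(x',\gamma x')$, we obtain
$$
d_0(x,y) \leq r_t \, d_t(x,y) + C .
$$
Put $K = (k + \theta'/2) r_t$, and let $f_1(x)$ be the maximum of $f(y) - K d_t(x,y)$ over the ball of radius $R_1$ about $x$. If $R$ is large compared to $R_1$ and $x$ is within distance one of $\Omega$, then on this ball
$$
f(y) - f(x) - K d_t(x,y) \leq C - \tfrac12 \theta' r_t\, d_t(x,y) .
$$
Thus $0 \leq f_1 - f \leq C$, and for large $R_1$ the maximum is attained in the ball of radius $R_1/2$. The triangle inequality now gives $f_1(x') - f_1(x) \leq K d_t(x,x')$ for $x'$ close to $x$. Mollify $f_1$ at a small scale depending on $\theta'$.
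\end{proof}

\begin{lemma}\label{fast}
For every $t$ and $r' < r_t$ there is a constant $C'$ such that, for all $x$ and $\xi$, some path $c$ of unit $F_t$-speed starting at $x$ satisfies
$$
b_\xi(c(T)) - b_\xi(x) \geq r' T - C' \quad \text{for all } T \geq 0 .
$$
\end{lemma}

\begin{proof}
Choose $\gamma$ with $\ell_0(\gamma) \geq r' \ell_t(\gamma)$, a closed $F_0$-geodesic in this class, and a strong stable arc through one of its points in $N$. The leaf $\xi$ meets a lift of this arc at bounded distance from $x$. The forward orbit of $X_\xi$ from that point follows a lift of the closed geodesic, and $b_\xi$ grows along it at unit rate. Let $c$ go from $x$ to the corresponding lift of a shortest $F_t$-loop in $\gamma$, and then follow that lift. After $n$ turns its length is $n\ell_t(\gamma) + O(1)$, and $b_\xi$ has grown by $n\ell_0(\gamma) + O(1)$.
\end{proof}

Finally, we describe the difference of two Busemann functions.

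\begin{lemma}\label{levels}
Let $\xi \neq \eta$, let $\beta = b_\eta - b_\xi$, and let $\rho = \min(\rho_I,\rho_{I'})$, where $I$ and $I'$ are the two arcs with endpoints $\xi, \eta$. Then $\beta$ is the first coordinate of a homeomorphism from $\Mt$ onto $\R^2$, and $\rho$ tends to zero at infinity on every strip $\{|\beta| \leq K\}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{contraction}, $\rho$ decreases along $X_\xi$ and $X_\eta$ wherever $\rho < \rho_0$. Hence $\rho \geq \min(\rho(x),\rho_0)$ on the backward orbits of both fields from a point $x$. On the set $\{\rho \geq s\}$, strict convexity gives $d\beta(X_\xi) \leq -a$ and $d\beta(X_\eta) \geq a$ for some $a = a(s) > 0$. So the two backward orbits form a curve $T_x$ on which $\beta$ is monotone. It tends to $+\infty$ along the orbit of $X_\xi$ and to $-\infty$ along the orbit of $X_\eta$.

Since $\beta$ is Lipschitz and backward orbits of $X_\xi$ stay at bounded distance, each set $\{\beta > c\}$ is connected. So is each set $\{\beta < c\}$. As $\beta$ has no critical points, each level set is a single properly embedded line. Moving $T_x$ along the level sets at unit speed gives the homeomorphism.

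The curves $T_x$ with $\rho(x) \geq s$ are quasi-geodesics with uniform constants and the same endpoints at infinity. By the Morse lemma they lie within bounded distance of any one of them, on which $\beta$ is proper. Hence $\{\rho \geq s\} \cap \{|\beta| \leq K\}$ is compact.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Isotopies associated to a family of Lagrangian graphs}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

If $\W$ were smooth, Theorem~A would follow from the method of characteristics. In general it is not, and we need two approximations. Here is the first.

\begin{lemma}\label{density}
Smooth functions are dense in $E$.
\end{lemma}

\begin{proof}
The space $E$ is stable under multiplication by smooth functions, so we may work in a smooth chart $(x_1,x_2,s)$ with $s$ a fiber coordinate. There $T\W$ is spanned by fields $Y_i = \partial_{x_i} + A_i \partial_s$ with $A_i$ of class $C^1$. If $v \in E$, the distribution
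$$
Y_i \partial_s v = \partial_s Y_i v - (\partial_s A_i)\, \partial_s v
$$
is a continuous function. Let $v^\nu$ be the mollifications of $v$, which converge to $v$ in $C^1$. By Friedrichs' lemma, the commutator of a $C^1$ vector field with the mollifiers tends to zero uniformly on any compactly supported continuous function. Applied to $\partial_s v$, this gives $Y_i \partial_s v^\nu \rightarrow Y_i\partial_s v$, and therefore $\partial_s Y_i v^\nu \rightarrow \partial_s Y_i v$, uniformly.
\end{proof}

\begin{proof}[Proof of Theorem~A]
All the hypotheses are open. By Lemma~\ref{density} and a partition of unity in $t$, we may assume that $v_t(z)$ is smooth in $(t,z)$. Write $\Phi_t = \Phi_{v_t}$. By~(ii) and admissibility, $(t,z) \mapsto (t,\Phi_t(z))$ is a $C^1$ embedding with log-Lipschitz derivatives. Choose a smooth family of covectors $n(t,z)$ transverse to the images of the fibers. For small $s$, the map $(t,z,s) \mapsto (t, \Phi_t(z) + s\, n(t,z))$ is a diffeomorphism onto its image, and both it and its inverse have log-Lipschitz derivatives. Hence there is a compactly supported $C^1$ function $K$ on $[0,1] \times T^*M$, with log-Lipschitz derivatives, such that
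$$
K(t,\Phi_t(z)) = -\partial_t v_t(z) .
$$
By Osgood's criterion, Hamilton's equations for $K$ have unique solutions. They define an isotopy $\psi_t$ of compactly supported homeomorphisms.

For each $\xi$, the function $u = b_\xi + (v_t)_\xi$ is smooth in $(t,x)$ and satisfies $\partial_t u + K(t,x,du) = 0$. Differentiating in $x$, we see that if $x(t)$ solves $\dot x = K_p(t,x,du(t,x))$, then $(x(t),du(t,x(t)))$ solves Hamilton's equations. By uniqueness, $\psi_1$ maps $\Phi_0(N)$ into $\Phi_1(N)$, which lies in the interior of $\lambda D_1$.

The assumption on $v_0$ implies that the segment from $z$ to $\Phi_0(z)$ misses $\kappa D_0$. So, in each cotangent plane, the curve cut out by $\Phi_0(N)$ winds once around every point of $\kappa D_0$. It follows that $\kappa D_0$ lies in a bounded component of the complement of $\Phi_0(N)$. The set $\{F_1^* \geq \lambda\}$ is connected, unbounded, and disjoint from $\psi_1(\Phi_0(N))$. Therefore it is disjoint from $\psi_1(\kappa D_0)$.

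Now approximate $K$ in $C^1$ by smooth functions supported in a fixed compact set. By the Arzel\`a--Ascoli theorem and uniqueness, their time-one maps converge uniformly to $\psi_1$. Eventually they too map $\kappa D_0$ into the interior of $\lambda D_1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Viscous Busemann functions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $H$ stands for $H_t$. It is uniformly convex in $p$, has locally Lipschitz first derivatives, and is smooth off the zero section. The constants $C$ do not depend on $t$, nor on the parameters $\eps, \delta \in (0,1]$ below. For a function $u$ on $\Mt$ we write
$$
L_u := \eps\Delta + H_p(x,du) \cdot d .
$$
By convexity, any two functions $u$ and $u'$ satisfy
\begin{equation}\label{convexity}
L_u(u' - u) \leq \bigl(\eps\Delta u' + H(x,du')\bigr) - \bigl(\eps\Delta u + H(x,du)\bigr) .
\end{equation}

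We shall use the maximum principle in the following form. Let $L = \eps\Delta + a \cdot d$, with $a$ a bounded vector field on an open set $\Omega \subset \Mt$. {\sl If $f \in C^2(\Omega) \cap C(\overline\Omega)$ is bounded above and $\sup_\Omega f > \sup_{\partial\Omega} f$, then there are points $x_n \in \Omega$ with $f(x_n) \rightarrow \sup f$ and $\limsup Lf(x_n) \leq 0$.} The boundary may be empty. For the proof, maximize $f - \chi/n$, where $\chi = (1 + \mathrm{dist}(o,\cdot)^2)^{1/2}$ has bounded gradient and Laplacian.

\begin{proposition}\label{cell}
There is $\eps_0 > 0$ such that for all $\eps \leq \eps_0$ and all $t$ there are a unique constant $c$ and a unique continuous function $v$ on $N$, with $\max v = 0$ and with continuous leafwise derivatives up to order two, for which
\begin{equation}\label{equation}
\eps\Delta u_\xi + H(x,du_\xi) = c \quad \text{on } \Mt, \text{ for every } \xi \in S .
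\end{equation}
Moreover,
\begin{gather}
|du_\xi| \leq C, \qquad H(x,du_\xi) \leq c + C\eps, \qquad c \geq \tfrac12 r_t^2 - C\eps, \label{leafwise}\\
|v_\xi - v_\eta| \leq C\rho_I \quad \text{for } \xi,\eta \in I . \label{transverse}
\end{gather}
\end{proposition}

To prove this, we first solve a discounted equation and then construct a barrier.

\begin{lemma}\label{discounted}
There is a continuous function $v$ on $N$, with continuous leafwise derivatives up to order two, such that
\begin{equation}\label{disc}
\eps\Delta u_\xi + H(x,du_\xi) = \delta v_\xi .
\end{equation}
It satisfies $|\delta v| \leq C$, $|du_\xi| \leq C$, and $\Delta u_\xi \geq -C$. If $\delta$ is small enough, depending on $\eps$ and $t$, then $\delta v \geq \frac12 r_t^2 - C\eps$.
\end{lemma}

\begin{proof}
For fixed $\xi$, \eqref{disc} is a semilinear equation for $v_\xi$ with quadratic growth in the gradient. The constants $-C\eps/\delta$ and $C/\delta$ are a subsolution and a supersolution. We solve the Dirichlet problem on large balls and pass to the limit using the interior estimates for such equations (see~\cite{GT, LU}). This gives a solution with $-C\eps \leq \delta v_\xi \leq C$, whose local $C^{2,\alpha}$ norms are bounded in terms of $\eps$ and $\delta$. The difference $f$ of two bounded solutions satisfies $Lf = \delta f$ for an operator $L$ as above, so it vanishes. By uniqueness and compactness, $v_\xi$ depends continuously on $\xi$ in $C^2_{\rm loc}$ and descends to $N$.

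Consider a point of $N$ where $\Delta u$ is minimal, and suppose the minimum is negative. If $du = 0$ there, then $\eps\Delta u = \delta v \geq -C\eps$. Otherwise $u$ is smooth near the point. Taking the Laplacian of~\eqref{disc} and using the homogeneity of $H$, we get
$$
L_u \Delta u + \operatorname{tr} H_{pp}(\nabla^2 u,\nabla^2 u) \leq C|du|\,|\nabla^2 u| + C|du|^2 + \delta(\Delta u - \Delta b) .
$$
At the minimum, the first term on the left is nonnegative, and so $|\nabla^2 u| \leq C(1 + |du|)$ there. In both cases $\Delta u \geq -C(1 + \sup|du|)$ everywhere. Equation~\eqref{disc} then gives $\sup |du|^2 \leq C(1 + \sup|du|)$. This proves the bounds on $du$ and $\Delta u$, and shows that
$$
H(x,du_\xi) \leq \delta v_\xi + C\eps .
$$

Let $v$ attain its minimum at $db_\xi(x)$, and put $m = \delta \min v$. Take the path $c$ of Lemma~\ref{fast} from this point. Up to time $T$ we have $\delta v_\xi \leq m + C\delta T$ along it. Therefore
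$$
r'T - C' \leq u_\xi(c(T)) - u_\xi(x) \leq T\bigl(2m + C\delta T + C\eps\bigr)^{1/2} .
$$
Take $T = \delta^{-1/2}$, let $\delta \rightarrow 0$, and then let $r' \rightarrow r_t$. We obtain $\liminf m \geq \frac12 r_t^2 - C\eps$, which is the last claim after increasing $C$.
\end{proof}

\begin{lemma}\label{barrier}
Given $C_0$, there are $\eps_0, \rho_1, \mu, C_1 > 0$ with the following property. Let $\eps \leq \eps_0$ and let $u \in C^2(\Mt)$ satisfy
$$
|du| \leq C_0, \qquad \eps\Delta u + H(x,du) \geq \tfrac12 r_t^2 - C_0\eps .
$$
If $\xi \in I$, then on $\{\rho_I \leq \rho_1\}$ there is a positive function $\Psi$ with $|d\log\Psi| \leq C_1$,
$$
L_u\Psi \leq -\mu\Psi, \qquad \text{and} \qquad C_1^{-1} \leq \frac{\Psi}{\rho_I\, e^{(b_\xi - u)/\sigma}} \leq C_1 .
$$
The same holds on all of $\Mt$ with $P(\cdot,\xi)$ in place of $\rho_I$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{regularization} to $f = b_\xi + \sigma\log\rho_I$, with $k = 1 - 3\theta$ and $\theta' = \theta$. By~\eqref{rho} and Lemma~\ref{contraction}, its hypothesis holds for $\Omega = \{\rho_I \leq \rho_1\}$ when $\rho_1$ is small. Since $(1-2\theta)^2 \leq 1 - 3\theta$, inequality~\eqref{convexity} gives
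$$
L_u(\tilde f - u) \leq -\tfrac32\theta r_t^2 + (C + C_0)\eps .
$$
The function $\Psi = e^{(\tilde f - u)/\sigma}$ satisfies
$$
L_u\Psi = \Psi\Bigl(\sigma^{-1} L_u(\tilde f - u) + \eps\sigma^{-2}|d\tilde f - du|^2\Bigr),
$$
and so has the required properties for small $\eps$. The proof for $P$ is identical.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{cell}]
Let $v$ be given by Lemma~\ref{discounted}, with $\delta$ small. Fix $\xi,\eta \in I$ and write $\rho = \rho_I$ and $L = L_{u_\xi}$. Apply Lemma~\ref{barrier} to $u = u_\xi$ and multiply the barrier by a constant, so that $\Psi$ is comparable to $\rho\, e^{(\max v - v_\xi)/\sigma}$. In particular $\Psi \geq \rho/C$.

Let $\tilde\beta$ be a mollification of $\beta = b_\eta - b_\xi$ at unit scale. By~\eqref{rho},
$$
|\tilde\beta - \beta| + |d\tilde\beta| + |\Delta\tilde\beta| \leq C\rho .
$$
Put $y = u_\eta - u_\xi - \tilde\beta = v_\eta - v_\xi + O(\rho)$. From~\eqref{convexity} and~\eqref{disc} we get $(L - \delta)y \leq C\rho$. Take $K = C(1 + \osc v)$ with $C$ large. Then $y + K\Psi$ is bounded below, satisfies $(L-\delta)(y + K\Psi) \leq 0$ on $\{\rho < \rho_1\}$, and is nonnegative on the boundary of this set. By the maximum principle it is nonnegative, that is,
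\begin{equation}\label{one-sided}
v_\xi - v_\eta \leq C(1 + \osc v)\, \rho\, e^{(\max v - v_\xi)/\sigma} \quad \text{wherever } \rho < \rho_1 .
\end{equation}

Apply this at a point where $v$ is maximal. It shows that $v \geq \max v - \frac12(1 + \osc v)$ on an arc of fixed length in the fiber through that point. Every point of $N$ can be joined to this arc by a leafwise path of length at most $C$, and $|\dW v| \leq C$. Hence $\osc v \leq \frac12(1 + \osc v) + C$, and so $\osc v \leq C$. Using~\eqref{one-sided} again, and exchanging $\xi$ and $\eta$, we obtain~\eqref{transverse}.

The functions $v - \max v$ are thus uniformly Lipschitz on $N$. Along a sequence $\delta \rightarrow 0$ they converge uniformly, and $\delta v$ converges to a constant $c$. As $\eps$ is fixed, interior estimates give convergence of the leafwise derivatives up to order two. The limit satisfies \eqref{equation}, \eqref{leafwise}, and~\eqref{transverse}.

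Suppose $(v',c')$ is another solution. Comparing the equations at a maximum and at a minimum of $v - v'$, we find $c = c'$. By the strong maximum principle, $v - v'$ is constant on the leaf through a maximum point, and this leaf is dense.
\end{proof}

\begin{proposition}\label{differentiable}
For fixed $\eps \leq \eps_0$, the solutions $v = v_t$ form a continuous path in $E$. The difference quotients of $\xi \mapsto u_\xi$ converge in $C^2_{\rm loc}(\Mt)$ to a non-constant function $w_\xi$ with $L_{u_\xi} w_\xi = 0$.
\end{proposition}

\begin{proof}
By uniqueness and the uniform estimates, $v_t$ and its leafwise derivatives up to order two are continuous in $t$. The difference $u_\eta - u_\xi$ solves the linear equation
\begin{equation}\label{linear}
\eps\Delta y + a \cdot dy = 0, \qquad a = \int_0^1 H_p\bigl(x, (1-s)\,du_\xi + s\,du_\eta\bigr)\, ds .
\end{equation}
By~\eqref{transverse} the difference quotients are locally bounded. So they are precompact in $C^2_{\rm loc}$, and any limit $w$ as $\eta \rightarrow \xi$ satisfies
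\begin{equation}\label{derivative}
L_{u_\xi} w = 0, \qquad |w - \partial_\xi b_\xi| \leq CP(\cdot,\xi) .
\end{equation}

These conditions determine $w$. Indeed, let $\Psi$ be the barrier of Lemma~\ref{barrier} that is comparable to $P(\cdot,\xi)$, and let $q$ be the difference of two solutions divided by $\Psi$. Then $q$ is bounded and satisfies
$$
L_{u_\xi} q + 2\eps\langle d\log\Psi, dq\rangle = (-L_{u_\xi}\Psi/\Psi)\, q, \qquad -L_{u_\xi}\Psi/\Psi \geq \mu ,
$$
so $q = 0$ by the maximum principle. The difference quotients therefore converge to a function $w_\xi$. The same compactness and uniqueness show that $w_\xi \in C^2_{\rm loc}$ depends continuously on $(t,\xi)$. Since
$$
\partial_\xi v_\xi = w_\xi - \partial_\xi b_\xi, \qquad \partial_\xi dv_\xi = dw_\xi - \partial_\xi db_\xi ,
$$
the path $v_t$ is continuous in $E$.

Differentiating $F_0^*(db_\xi) = 1$ in $\xi$ shows that $\partial_\xi b_\xi$ is constant along the orbits of $X_\xi$. It is not constant on $\Mt$, because $\partial_\xi db_\xi \neq 0$. As $P$ tends to zero along forward orbits, \eqref{derivative} shows that $w_\xi$ is not constant either.
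\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Admissibility and the embedding theorem}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We recall a theorem of Hartman and Wintner~\cite{HW}. Let $y$ be a non-constant solution of $\eps\Delta y + a \cdot dy = 0$ on a connected surface, with $a$ continuous, and let $x_0$ be a critical point. Then, in a conformal coordinate centered at $x_0$,
$$
y - y(x_0) = h + o(|x|^m), \qquad dy = dh + o(|x|^{m-1}),
$$
where $h$ is a nonzero homogeneous harmonic polynomial of degree $m \geq 2$. In particular, $x_0$ is an isolated zero of $dy$ with nonzero index.

\begin{proposition}\label{admissible}
The functions $v_t$ are admissible.
\end{proposition}

\begin{proof}
We must show that $\xi \mapsto du_\xi(x)$ is an injective immersion for every $x$.

Fix $\xi \neq \eta$, put $y = u_\eta - u_\xi$, and take $\beta$ and $\rho$ from Lemma~\ref{levels}. The function $y$ solves~\eqref{linear}, and by~\eqref{transverse} we have $|y - \beta| \leq C\rho \leq K$ for some constant $K$.

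{\sl Every set $\{y > s\}$ is connected.} It contains the connected set $A = \{\beta > s + K\}$. Suppose that it has a component $U$ disjoint from $A$, so that $|\beta - s| \leq K$ on $U$. Choose $e > 0$ such that $y > s + 2e$ somewhere in $U$. By the maximum principle, the set $U \cap \{y > s + 2e\}$ is unbounded. By Lemma~\ref{levels}, $|y - \beta| < e$ outside a compact subset $Q$ of the strip $\{|\beta - s| \leq K+1\}$. Use the coordinates $(\beta,\zeta)$ of that lemma, and take a point of $U \cap \{y > s+2e\}$ at which $|\zeta|$ exceeds all its values on $Q$. At this point $\beta > s + e$. Keep $\zeta$ fixed and increase $\beta$ up to $s + K + 1$. This path stays in $\{y > s\}$ and ends in $A$, a contradiction.

In the same way, every set $\{y < s\}$ is connected. Suppose now that $x_0$ is a critical point of $y$, and let $s = y(x_0)$. There are four short rays from $x_0$ on which $y - s$ has alternating signs. Join the first to the third in $\{y > s\}$, and the second to the fourth in $\{y < s\}$. We obtain two closed curves in the plane that cross exactly once, which is impossible. Thus $du_\xi(x) \neq du_\eta(x)$ for all $x$.

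The derivative of $\xi \mapsto du_\xi(x)$ is $dw_\xi(x)$. A zero of $dw_\xi$ would be isolated and of nonzero index. It would then persist for the difference quotients of Proposition~\ref{differentiable}, which we have just shown to have no critical points.
\end{proof}

It remains to examine the two ends of the path. We begin with $t = 0$.

\begin{lemma}\label{start}
As $\eps \rightarrow 0$, the covectors $\dW v_0$ tend to zero uniformly.
\end{lemma}

\begin{proof}
Write $v = v_0$ and $H = H_0$, so that $H(x,db_\xi) = 1/2$. Evaluating~\eqref{equation} at the extrema of $v$ gives $c = 1/2 + O(\eps)$. By~\eqref{leafwise},
$$
dv_\xi(X_\xi) \leq F_0^*(du_\xi) - 1 \leq C\eps .
$$
The functions $v$ are uniformly Lipschitz on $N$, and any of their limits as $\eps \rightarrow 0$ is non-increasing along the flow. The flow preserves volume and is transitive, so the limit is constant. Hence $\osc v \rightarrow 0$.

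We now work on a leaf and drop the index $\xi$. Put $G = |dv|^2$. Uniform convexity and~\eqref{equation} give, for some fixed $c_1 > 0$,
$$
L_u v \geq \eps\Delta v + H(x,du) - H(x,db) + c_1 G \geq c_1 G - C\eps .
$$
The function $H(x,db + q) - 1/2$ vanishes identically for $q = 0$, so its covariant derivative in $x$ is $O(|q|)$ for bounded $q$. The solution is of class $C^3$. Differentiating~\eqref{equation} and using Bochner's formula, we obtain $L_u G \geq -CG - C\eps$. For a large fixed $K$ it follows that $L_u(G + Kv) \geq G - C\eps$. At a maximum of $G + Kv$ on $N$ we thus have $G \leq C\eps$, and consequently $\sup G \leq C\eps + K\osc v$.
\end{proof}

\begin{proof}[Proof of Theorem~B]
By Propositions~\ref{differentiable} and~\ref{admissible}, $v_t$ is a continuous path of admissible functions. By Lemma~\ref{start}, the condition at $t = 0$ holds for small $\eps$.

Let $t = 1$, so that $r_t = r$. Choose $\theta' > 0$ with $(1+\theta') r < \lambda$, and apply Lemma~\ref{regularization} to $f = b_\xi$ with $k = 1$ and $\Omega = \Mt$. The function $\tilde f - u_\xi$ is bounded, and by~\eqref{convexity}
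$$
L_{u_\xi}(\tilde f - u_\xi) \leq C'\eps + \tfrac12(1+\theta')^2 r^2 - c .
$$
By the maximum principle, the right-hand side cannot be negative. Together with~\eqref{leafwise} this gives
$$
F_1^*(du_\xi)^2 \leq (1+\theta')^2 r^2 + 2(C + C')\eps ,
$$
which is less than $\lambda^2$ for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Let $\lambda > r$ and $0 < \kappa < 1$. Theorems~A and~B give a Hamiltonian diffeomorphism that maps $\kappa D_0$ into $\lambda D_1$. Its conjugate by the dilation of ratio $\kappa$ is Hamiltonian and maps $D_0$ into $(\lambda/\kappa) D_1$. So the infimum is at most $r$.

The opposite inequality is the known obstruction, and we include a short proof. It uses the graph selector theorem (see~\cite{PPS}): if a Lagrangian submanifold of the cotangent bundle of a closed manifold is Hamiltonian isotopic to the graph of a closed form $\omega$, then there is a Lipschitz function $h$ such that $\omega + dh$ lies in it almost everywhere.

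Suppose that $\psi(D_0) \subset \lambda D_1$, and fix a nontrivial class $\gamma$. The leaf through a closed $F_0$-geodesic in $\gamma$ defines a closed form $\omega$ on the cylinder $\Mt/\langle\gamma\rangle$, with $F_0^*(\omega) = 1$ and period $\ell_0(\gamma)$. Let $U$ be a relatively compact neighborhood, in the cylinder, of a shortest $F_1$-loop in $\gamma$. The Hamiltonian isotopy that ends at $\psi$ lifts to the cotangent bundle of the cylinder and moves base points by a bounded amount. We may therefore cut off its Hamiltonian outside a large compact annulus without changing the part of $\psi(\operatorname{graph}\omega)$ that lies over $U$. Embed this annulus in a torus and extend $\omega$ to a closed form. The graph selector then satisfies $F_1^*(\omega + dh) \leq \lambda$ almost everywhere in $U$. Mollifying $h$ and integrating along the loop, we get $\ell_0(\gamma) \leq \lambda\,\ell_1(\gamma)$.
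\end{proof}

\begin{proof}[Proof of Theorem~D]
Hamiltonian diffeomorphisms preserve volume, and the volume of $\lambda D_1$ is $\lambda^2$ times that of $D_1$. Let $\lambda$ decrease to $r$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%
\section{Final remarks}
%%%%%%%%%%%%%%%%%%%%%%%

The smoothness and quadratic convexity of $F_1$ play no role in the statement of Theorem~C. Both of its sides vary continuously under uniform approximation, so it holds for every continuous field of norms, symmetric or not.

If both metrics are Anosov, the theorem applies in both directions. The least $\log\lambda$, in the sense of an infimum, such that each codisc bundle can be moved into $\lambda$ times the other is then $\sup_\gamma |\log(\ell_0(\gamma)/\ell_1(\gamma))|$. This computes a coarse version of the symplectic Banach--Mazur distance. The distance of~\cite{SZ} asks in addition that the composition of the two embeddings be isotopic to the inclusion, and we do not prove this.

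Our construction leaves two further points open. The curves $\xi \mapsto du_\xi(x)$ are embedded, but we have not shown that they are convex. We also make essential use of hyperbolicity, through the barrier of Lemma~\ref{barrier}.

\begin{question}
If $r < 1$, is there a Finsler metric that is pointwise smaller than $F_1$ and whose geodesic flow is smoothly conjugate to that of $F_0$?
\end{question}

\begin{question}
Does Theorem~C remain true if $F_0$ is only assumed to have no conjugate points?
\end{question}

\end{document}
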